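# A Lorenz attractor in Rayleigh–Bénard convection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Boussinesq equations for a fluid that is heated uniformly from below in a rectangular box with stress-free walls. We show that the full system has a Lorenz attractor for an open set of values of the Rayleigh number, the Prandtl number, and the side lengths. The attractor is asymptotically stable in the entire phase space, and it occurs arbitrarily close to the onset of convection. The proof uses two successive blow-ups of a degenerate bifurcation point, which lead to the Shimizu–Morioka system.

## 1. Introduction and main result

We consider the Boussinesq equations
$$
\partial_tu+(u\cdot\nabla)u+\nabla p=\Delta u+R\,\theta e_3,\qquad
P(\partial_t\theta+u\cdot\nabla\theta)=\Delta\theta+u_3,\qquad \nabla\cdot u=0,
\tag{1.1}
$$
in the box $\Omega=(0,L_1)\times(0,L_2)\times(0,\pi)$. Here $u$ is the velocity and $\theta$ is the deviation of the temperature from the linear conduction profile. The Prandtl number is $P$, and the Rayleigh number is $\pi^4R$. All walls are stress-free, the top and bottom have fixed temperature, and the sides are insulated:
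$$
u\cdot n=0,\quad \partial_nu_{\rm tan}=0\ \text{ on }\partial\Omega;\qquad
\theta=0\ \text{ for }x_3\in\{0,\pi\};\qquad \partial_n\theta=0\ \text{ on the sides}.
\tag{1.2}
$$

Lorenz [1] obtained his equations by keeping three modes of Saltzman's Fourier expansion [2] of this problem. Tucker [3] proved that the truncated system has a strange attractor. This says nothing about (1.1) itself. In fact, Curry, Herring, Loncaric and Orszag [4] found numerically that the chaos of low-order planar truncations disappears when enough modes are kept. The question addressed here is whether the untruncated problem has a Lorenz attractor. It is a concrete case of the proposal of Ruelle and Takens [5] that irregular fluid motion is governed by strange attractors.

To state the result, extend $(u,\theta)$ to a three-torus by reflection in the walls. The component $u_i$ is then odd in $x_i$ and even in the other variables, while $\theta$ is odd in $x_3$ and even in $x_1,x_2$. Our phase space $\mathcal H$ consists of all $H^2$ fields with these parities and with $\nabla\cdot u=0$.

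We say that a flow in dimension three has a *Lorenz attractor* if it has a compact trapping region in which the conditions of the geometric model of Afraimovich, Bykov and Shilnikov [6] hold. These conditions ask for a saddle with a one-dimensional unstable manifold, and for a cross-section whose return map is uniformly hyperbolic away from the stable manifold of the saddle. They persist under small smooth perturbations. We use the name Lorenz attractor for the maximal invariant set in the trapping region. This set has positive topological entropy, and each of its orbits has a positive Lyapunov exponent.

**Theorem 1.1.** *There are numbers $R_*=6.7500\ldots$ and $L_*=\pi\cdot435.005\ldots$, and a nonempty open set $\mathcal O$ of parameters $(R,P,L_1,L_2)$ with $3<P<9/2$, such that the following holds.*

1. *For every parameter in $\mathcal O$, the system (1.1), (1.2) has a three-dimensional locally invariant manifold in $\mathcal H$ on which the flow has a Lorenz attractor $\mathcal A$.*
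2. *The set $\mathcal A$ is asymptotically stable in $\mathcal H$. In particular, its basin of attraction is open.*
3. *The number $R_*$ is the threshold of linear instability of the state of rest in the box with $L_1=L_2=L_*$. The closure of $\mathcal O$ contains a point $(R_*,P_*,L_*,L_*)$.*

As far as we know, this is the first proof of a strange attractor, or of chaos of any kind, in the classical Rayleigh–Bénard problem. The box is wide, and we give no lower bound on the size of $\mathcal O$. We make no claim about planar flows or no-slip walls.

The proof shares two features with the approach of Arioli and Koch [7] to a Hopf bifurcation in the planar Navier–Stokes equations. They expand in a trigonometric basis adapted to stress-free walls, and they blow up the bifurcation point so that the rescaled problem has a nondegenerate limit. We use such a blow-up twice. The first is centered at the state of rest, in a box where exactly four modes lose stability together. The second is centered at an equilibrium of the resulting cubic system that has a triple eigenvalue zero. Its limit is the Shimizu–Morioka system, for which Capiński, Turaev and Zgliczyński [8] proved the existence of a Lorenz attractor. Their theorem is the only computer-assisted ingredient.

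We mention the closest earlier work. Chaotic amplitude equations have been derived for convection with additional effects, such as salinity, rotation, or a magnetic field [9, 10, 11]. The role of the Shimizu–Morioka system as a normal form at a symmetric triple eigenvalue zero is explained in [11, 12], and we follow this reduction in Section 3. Lorenz-like chaos in a one-dimensional model of a heated loop was studied in [13]. Vakulenko [14] obtains hyperbolic dynamics in convection systems by designing spatially inhomogeneous data. Cadiot [15] recently gave a computer-assisted proof of a transverse homoclinic orbit for planar Kolmogorov flow. This yields a chaotic invariant set, which is not shown to be attracting. Theorem 1.1 provides a robust attractor, in a problem with no adjustable function.

The linearization of (1.1) at rest is self-adjoint, so any complicated dynamics near onset has to come from the nonlinear terms. In our case it comes from the weakly damped vertical vorticity. The importance of this field for stress-free convection was discovered by Siggia and Zippelius [16]; see also Busse and Bolton [17].

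In Section 2 we choose the box and carry out the first blow-up. Section 3 contains the second blow-up and the proof of Theorem 1.1, based on bounds for the cubic coefficients that are stated in Lemma 3.1. These bounds are proved in Section 4.

## 2. Amplitude equations

Let $X=(u,\theta)$, and let $\Pi$ be the Leray projection. We write (1.1) as
$$
M\partial_tX=LX-B(X,X),
\tag{2.1}
$$
where $MX=(u,RP\theta)$ and
$$
LX=\bigl(\Pi(\Delta u+R\theta e_3),\,R(\Delta\theta+u_3)\bigr),\qquad
B(X,X')=\bigl(\Pi(u\cdot\nabla u'),\,RP\,u\cdot\nabla\theta'\bigr).
$$
Denote by $\langle X,X'\rangle$ the average of $u\cdot\bar u'+\theta\bar\theta'$ over the torus. The operator $L$ is symmetric for this product, and $B(X,\cdot)$ is antisymmetric for real $X$. The map $B$ is bounded from $H^2\times H^2$ to $H^1$.

Consider Fourier modes with horizontal wave vector $k$ and vertical wavenumber $n$, and set $K=|k|^2$. Modes with $u_3=0$ or $K=0$ are damped. The remaining eigenvalues $\mu$ of $M^{-1}L$ are the roots of
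$$
(\mu+K+n^2)(P\mu+K+n^2)=\frac{RK}{K+n^2}.
\tag{2.2}
$$
One root is always negative. The other has the sign of $R-(K+n^2)^3/K$, so it is negative if $n\ge2$ and $R<108$.

For $n=1$, the function $(K+1)^3/K$ is strictly convex, with minimum $27/4$ at $K=1/2$. For any $r>1$, it takes equal values at
$$
K_-=\frac1{r(r+1)},\qquad K_+=r^3K_- .
$$
We choose
$$
r^3=\frac{94617}{94613},\qquad R_*=\frac{(K_-+1)^3}{K_-},\qquad
\ell^2=\frac{K_-}{94613},\qquad L_*=\frac\pi\ell .
\tag{2.3}
$$
Then $|K_\pm-\frac12|<1.1\cdot10^{-5}$ and $|R_*-\frac{27}4|<10^{-8}$. We call $(R,L_1,L_2)=(R_*,L_*,L_*)$ the *critical point*. Define
$$
k_j=\Bigl(\frac{\pi(218+j)}{L_1},\frac{\pi(217-j)}{L_2}\Bigr),\qquad K_j=|k_j|^2,\qquad j\in J=\{-2,-1,0,1\}.
$$
At the critical point we have
$$
k_j=k_0+jq,\qquad K_j=K_-+(j^2+j)|q|^2,\qquad q=\ell\,(1,-1).
\tag{2.4}
$$
Thus $K_0=K_{-1}=K_-$ and $K_1=K_{-2}=K_+$.

**Lemma 2.1.** *At the critical point, the kernel of $L$ in $\mathcal H$ is four-dimensional, with one mode for each $k_j$. All other eigenvalues of $M^{-1}L$ are negative.*

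**Proof.** We have to find the pairs of nonnegative integers $(a,b)$ with $94613\le a^2+b^2\le94617$. The numbers
$$
94614=2\cdot3\cdot15769,\qquad 94615,\qquad 94616=8\cdot11827
$$
are not sums of two squares, since $3\nmid15769$ and $94615\equiv11827\equiv3\pmod4$. The number $94613$ is prime, and $94617=3^2\cdot10513$ with $10513$ prime. Up to order, each of them therefore has only one representation, namely $218^2+217^2$ and $219^2+216^2$, respectively. ∎

Near the critical point, denote by $\mu_j$ the larger root of (2.2) for $K=K_j$ and $n=1$. There are four such eigenvalues but only three parameters $R,L_1,L_2$. The resulting constraint involves the number
$$
\varrho=\frac{2r+1}{r^2(r+2)}\in(0.9999,\,1).
$$

**Lemma 2.2.** *For every $P>0$, the map $(R,L_1,L_2)\mapsto(\mu_1,\mu_0,\mu_{-1})$ is a local diffeomorphism at the critical point. To first order,*
$$
\mu_{-2}=\mu_1+3\varrho\,(\mu_0-\mu_{-1}).
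\tag{2.5}
$$

**Proof.** At $\mu=0$, equation (2.2) gives $\partial_R\mu>0$ and $\partial_K\mu=(K^{-1}-2)/(1+P)$. The ratio of the values of $\partial_K\mu$ at $K_+$ and at $K_-$ is $-\varrho$. Since $K_j$ is a quadratic polynomial in $j$, we have $K_1-K_{-2}=3(K_0-K_{-1})$ for all $L_1,L_2$. This proves (2.5).

Now suppose that a first-order variation leaves $\mu_1,\mu_0,\mu_{-1}$ unchanged. Then $K_0$ and $K_{-1}$ vary by the same amount, and hence so do $L_1$ and $L_2$. So $K_0$ and $K_1$ vary in the same direction. But $\partial_K\mu$ has opposite signs at $K_-$ and $K_+$, while $\partial_R\mu$ is positive at both. Thus the variation is zero. ∎

Let $\mathcal K$ be the set of the sixteen vectors obtained from the $k_j$ by changing the signs of their components. At the critical point, define for $k\in\mathcal K$
$$
X_k=(u_k,\theta_k),\qquad
u_k=\Bigl(\frac{ik}{K}\cos x_3,\ \sin x_3\Bigr)e^{ik\cdot x},\qquad
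\theta_k=\frac{\sin x_3}{K+1}\,e^{ik\cdot x}.
\tag{2.6}
$$
The kernel of $L$ consists of the fields $X_A=\sum_{k\in\mathcal K}A_kX_k$ with $A\in\mathbb R^J$. Here $A_k=A_j$ if $k$ is obtained from $k_j$. We also have
$$
N_j:=\langle MX_{k_j},X_{k_j}\rangle=(1+P)\,\frac{K_j+1}{2K_j}.
$$
The field $B(X_A,X_A)$ contains only the vertical wavenumbers $0$ and $2$, on which $L$ is invertible. So we can define cubic forms
$$
C_i(A)=N_i^{-1}\bigl\langle B(X_A,Z_A)+B(Z_A,X_A),\,X_{k_i}\bigr\rangle,\qquad Z_A=L^{-1}B(X_A,X_A).
\tag{2.7}
$$

We will use the following standard invariant manifold theorem twice; see [18, Chapter 6] and [19].

**Proposition 2.3.** *Let $\mathcal B\le-b<0$ be a self-adjoint operator on a Hilbert space $\mathcal Y$. Consider the system*
$$
\dot x=\varphi(x,y),\qquad \dot y=\mathcal By+\psi(x,y),\qquad x\in\mathbb R^d,\quad y\in{\rm Dom}\,|\mathcal B|^{1/2},
$$
*where $(\varphi,\psi)$ takes values in $\mathbb R^d\times\mathcal Y$ and has finite $C^{s+1}$ norm. If the Lipschitz constants of $\varphi$ and $\psi$ are small enough, depending on $b$ and $s$, then there is an invariant graph $y=h(x)$ with $\|h\|_{C^s}\le c\,\|\psi\|_{C^{s+1}}$. The constant $c$ depends only on $b$, $s$, and a bound on the $C^{s+1}$ norm of $(\varphi,\psi)$. The graph attracts all solutions exponentially. A compact set that is asymptotically stable within the graph is asymptotically stable in the whole space.*

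The first blow-up can now be described as follows.

**Proposition 2.4.** *Let $P_0\in(3,9/2)$, and let $\hat\mu\in\mathbb R^J$ satisfy (2.5) and belong to a fixed bounded set. For each small $\eta>0$, there is a nonempty open set of parameters, within a distance $O(\eta)$ of $(R_*,P_0,L_*,L_*)$, for which (2.1) has an attracting four-dimensional locally invariant manifold. If the amplitudes on this manifold are written as $\eta A$, and time is multiplied by $\eta^2$, then the flow is given by*
$$
\dot A_i=\hat\mu_iA_i-C_i(A)+O(\eta),\qquad i\in J.
\tag{2.8}
$$
*Here $C_i$ is evaluated at $P_0$. The error is measured in $C^4(\{|A|\le2\})$ and is uniform in $P_0$ and $\hat\mu$.*

**Proof.** By Lemma 2.2, the conditions
$$
|P-P_0|<\eta,\qquad 3<P<\tfrac92,\qquad |\mu_j-\eta^2\hat\mu_j|<\eta^3\quad(j=1,0,-1)
$$
define a nonempty open set of parameters near the critical point. On this set, $\mu_{-2}=\eta^2\hat\mu_{-2}+O(\eta^3)$. By Lemma 2.1, the rest of the spectrum is negative and bounded away from zero.

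Cut off the nonlinearity outside a small fixed ball in $\mathcal H$, and apply Proposition 2.3 with $s=8$. The Sobolev spaces $H^1$ and $H^2$ play the roles of $\mathcal Y$ and ${\rm Dom}\,|\mathcal B|^{1/2}$. All constants are uniform in the parameters.

Let $a$ denote the unscaled amplitudes. The invariance equation shows that the graph is $Z_a+O(\eta|a|^2+|a|^3)$. The reduced equation has no quadratic term, because $B(X_a,X_a)$ has no component with vertical wavenumber $1$. Hence
$$
\dot a_i=\mu_ia_i-C_i(a)+O(\eta|a|^3+|a|^4),
$$
with the corresponding bounds on derivatives. Setting $a=\eta A$ and rescaling time yields (2.8). ∎

## 3. The associated three-dimensional flow

Our goal in this section is to find a Lorenz attractor for (2.8). We use the following result.

**Theorem 3.1** (Capiński, Turaev, Zgliczyński [8]). *For an open set of parameters $(\alpha,\lambda)$, the Shimizu–Morioka system*
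$$
x'=y,\qquad y'=x-\lambda y-xz,\qquad z'=-\alpha z+x^2
\tag{3.1}
$$
*has a Lorenz attractor.*

We fix one such pair $(\alpha,\lambda)$. The information that we need about the cubic forms is expressed in terms of
$$
g=\frac{P^2}{2(1+P)},\qquad
\nu_{jm}=\frac{j+m+1}{j-m}\quad(j\ne m),\qquad \nu_{jj}=0.
$$
For $3\le P\le9/2$ we have $9/8\le g\le81/44$.

**Lemma 3.1.** *Let $3\le P\le9/2$. Then*
$$
C_i(A)=\sum_{\substack{j,l,m\in J\\ j+l-m=i}}c_{jlm}A_jA_lA_m+A_i\sum_{l\in J}\gamma_{il}A_l^2,
\tag{3.2}
$$
*with real coefficients that depend smoothly on $P$. There is a number $\gamma=\gamma(P)>g$ such that, for all indices,*
$$
|c_{jlm}-g-\nu_{jm}|\le0.005,\qquad |\gamma_{i0}-\gamma|\le0.05 .
\tag{3.3}
$$

The proof is given in Section 4.

Let $g_i$ be the coefficient of $A_iA_0^2$ in $C_i$. We choose $\hat\mu_0=g_0$. Then the point with $A_0=1$ and all other amplitudes zero is an equilibrium of (2.8), apart from the error term. Set
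$$
\xi=A_0-1,\qquad m_1=\hat\mu_1-g_1,\qquad m_2=\hat\mu_{-1}-g_{-1},\qquad \Gamma=\hat\mu_{-2}-g_{-2}.
$$
By (3.2), the system (2.8) takes the form
$$
\begin{aligned}
\dot A_1&=m_1A_1-b_1A_{-1}-e_1A_{-1}A_{-2}+\mathcal R_1,\\
\dot A_{-1}&=-b_2A_1+m_2A_{-1}-(e_2A_1+e_3A_{-1})A_{-2}+\mathcal R_{-1},\\
\dot A_{-2}&=\Gamma A_{-2}-(e_4A_{-1}+e_5A_1)A_{-1}+\mathcal R_{-2},\\
\dot\xi&=-2g_0\,\xi+\mathcal R_0 .
\end{aligned}
\tag{3.4}
$$
Each remainder is the sum of a polynomial and the error term $O(\eta)$. With $\zeta=(A_1,A_{-1},A_{-2})$, the polynomial parts satisfy
$$
\mathcal R_{\pm1},\ \mathcal R_{-2}=O\bigl(|\xi||\zeta|+|\zeta|^3\bigr),\qquad
\mathcal R_0=O\bigl(\xi^2+|\zeta|^2\bigr).
\tag{3.5}
$$

The coefficients are read off from (3.2) and (3.3). In the following table, "$\approx$" means equality up to the error given in the last column.

| Coefficient | Error |
|---|---|
| $b_1=c_{0,0,-1}\approx g$ | $0.005$ |
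| $b_2=c_{0,0,1}\approx g-2$ | $0.005$ |
| $e_1=c_{0,-1,-2}+c_{-1,0,-2}\approx 2g-\frac52$ | $0.01$ |
| $e_2=c_{1,-2,0}+c_{-2,1,0}\approx 2g+\frac52$ | $0.01$ |
| $e_3=c_{0,-2,-1}+c_{-2,0,-1}\approx 2g+2$ | $0.01$ |
| $e_4=c_{-1,-1,0}\approx g$ | $0.005$ |
| $e_5=c_{-1,0,1}+c_{0,-1,1}\approx 2g-\frac52$ | $0.01$ |
| $g_0=c_{0,0,0}+\gamma_{00}\approx g+\gamma$ | $0.06$ |
| $g_i=c_{i,0,0}+c_{0,i,0}+\gamma_{i0}\approx 2g+\nu_{i0}+\gamma\quad(i\neq0)$ | $0.06$ |

In the last line, $\nu_{10}=2$, $\nu_{-1,0}=0$, and $\nu_{-2,0}=\frac12$.

Notice that $b_1$ and $b_2$ have opposite signs. This allows a Jordan block in the first two equations of (3.4). Define
$$
m=\sqrt{-b_1b_2},\qquad E_1=b_2e_1+b_1e_2+me_3,\qquad E_2=\frac m{b_1}\Bigl(e_4\frac m{b_1}+e_5\Bigr).
$$

**Lemma 3.2.** *The numbers $g_0,b_1,m,E_1,E_2$ are positive for all $P\in[3,9/2]$. For every small $\varepsilon>0$, there exist $P_0\in(3,9/2)$ and a vector $\hat\mu$, bounded uniformly in $\varepsilon$, such that $\hat\mu$ satisfies (2.5), $\hat\mu_0=g_0$, and*
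$$
m_1+m_2=-\varepsilon\lambda,\qquad m_1m_2-b_1b_2=-\varepsilon^2,\qquad
\Gamma=-\varepsilon\alpha,\qquad m_1=m+O(\varepsilon).
\tag{3.6}
$$

**Proof.** The table shows that $g_0>2$, that $b_1>1$, and that $m$ lies within $0.01$ of $m_*=\sqrt{g(2-g)}>0.54$.

Up to an error less than $0.2$, the number $E_1$ equals $4g^2-4g+5+m_*(2g+2)$, which exceeds $5$. Up to an error less than $0.05$, the second factor of $E_2$ equals $m_*+2g-\frac52$. This is a concave function of $g$, and it exceeds $0.7$ at both ends of the interval $[9/8,81/44]$. So $E_1$ and $E_2$ are positive.

For any $P$, the first two equations in (3.6) are solved by
$$
m_1=-\tfrac12\varepsilon\lambda+\sqrt{m^2+\varepsilon^2(1+\lambda^2/4)},\qquad m_2=-\varepsilon\lambda-m_1 .
$$
This determines $\hat\mu_{\pm1}$. The constraint (2.5) then gives
$$
\Gamma=g_1+m_1+3\varrho\,(g_0-g_{-1}-m_2)-g_{-2}.
$$
When the values from the table are inserted, the number $\gamma$ cancels. At $\varepsilon=0$ we obtain
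$$
\bigl|\Gamma-\bigl(\tfrac32-3g+4m_*\bigr)\bigr|<0.6 .
$$
The expression in parentheses is larger than $2$ at $P=3$, and smaller than $-1.8$ at $P=9/2$. So for small $\varepsilon$, the continuous function $\Gamma+\varepsilon\alpha$ of $P$ has a zero $P_0$ in between. ∎

We are now ready for the second blow-up.

**Proof of Theorem 1.1.** Let $\varepsilon>0$ be small. Choose $P_0$ and $\hat\mu$ as in Lemma 3.2, and apply Proposition 2.4 with $\eta=\varepsilon^4$. By compactness of $[3,9/2]$, the five numbers in Lemma 3.2 are bounded above and below, uniformly in $\varepsilon$.

Set $Y=m_1A_1-b_1A_{-1}$, so that $A_{-1}=(m_1A_1-Y)/b_1$. By (3.4) and (3.6),
$$
\begin{aligned}
\dot A_1&=Y-e_1A_{-1}A_{-2}+\mathcal R_1,\\
\dot Y&=-\varepsilon\lambda Y+\varepsilon^2A_1+\bigl(b_1e_2A_1+(b_1e_3-m_1e_1)A_{-1}\bigr)A_{-2}+m_1\mathcal R_1-b_1\mathcal R_{-1}.
\end{aligned}
$$
Introduce new variables $x,y,z,w$ by
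$$
A_1=\frac{\varepsilon^{3/2}x}{\sqrt{E_1E_2}},\qquad
Y=\frac{\varepsilon^{5/2}y}{\sqrt{E_1E_2}},\qquad
A_{-2}=-\frac{\varepsilon^2z}{E_1},\qquad
\xi=\varepsilon^{5/2}w .
\tag{3.7}
$$
On bounded sets of these variables, we have $A_{-1}=(m/b_1)A_1+O(\varepsilon^{5/2})$. Since $m^2=-b_1b_2$, the quadratic term in the equation for $\dot Y$ is $E_1A_1A_{-2}+O(\varepsilon^{9/2})$. The quadratic term in the equation for $\dot A_{-2}$ is $-E_2A_1^2+O(\varepsilon^4)$. By (3.5) and the choice of $\eta$, the remainders $\mathcal R_{\pm1}$ and $\mathcal R_{-2}$ are $O(\varepsilon^4)$, and $\mathcal R_0$ is $O(\varepsilon^3)$. Thus
$$
\begin{aligned}
\dot x&=\varepsilon\bigl[\,y+O(\varepsilon^{1/2})\bigr],\\
\dot y&=\varepsilon\bigl[\,x-\lambda y-xz+O(\varepsilon^{1/2})\bigr],\\
\dot z&=\varepsilon\bigl[-\alpha z+x^2+O(\varepsilon^{1/2})\bigr],\\
\dot w&=-2g_0w+O(\varepsilon^{1/2}).
\end{aligned}
\tag{3.8}
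$$
These estimates hold in $C^4$ on bounded sets, since differentiation with respect to the new variables introduces no negative powers of $\varepsilon$.

Fix a ball in $\mathbb R^3$ whose interior contains the trapping region of (3.1). Cut off all terms in (3.8), except for $-2g_0w$, outside the product of this ball with $[-1,1]$. For small $\varepsilon$, Proposition 2.3 yields an attracting invariant graph $w=h(x,y,z)$ with $\|h\|_{C^3}=O(\varepsilon^{1/2})$.

After a rescaling of time, the vector field on this graph differs from (3.1) by $O(\varepsilon^{1/2})$ in $C^3$ on the ball. By Theorem 3.1 and the persistence of the geometric model, it has a Lorenz attractor $\mathcal A$ if $\varepsilon$ is small. This set lies in the interior of the region where both cutoffs are inactive. The last statement of Proposition 2.3, applied to each of the two reductions, shows that $\mathcal A$ is asymptotically stable in $\mathcal H$. This proves parts 1 and 2.

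Let $\mathcal O$ be the union, over all small $\varepsilon$, of the open sets given by Proposition 2.4. Part 3 follows from Lemma 2.1 and equation (2.2), with $P_*$ any accumulation point of $P_0$ as $\varepsilon\to0$. ∎

**Remark.** The reflection $x_1\mapsto L_1-x_1$ acts on the amplitudes by $A_j\mapsto(-1)^jA_j$. In the variables (3.7), it is the symmetry $(x,y,z)\mapsto(-x,-y,z)$ of (3.1). If the cutoffs are chosen symmetric, then both reductions preserve it. So the two wings of $\mathcal A$ correspond to convection patterns that are mirror images of each other.

## 4. Remaining estimates

It remains to prove Lemma 3.1. Throughout this section, $(R,L_1,L_2)$ is the critical point and $3\le P\le9/2$. For any horizontal vector $a$ we write $K_a=|a|^2$.

### 4.1. The interaction of modes

Let $S(X,X')=B(X,X')+B(X',X)$. For vectors $a,b,d,f\in\mathcal K$ with $a+b=d+f$, define
$$
H(d,f\,|\,a,b)=\bigl\langle S\bigl(X_{-f},\,L^{-1}S(X_a,X_b)\bigr),\,X_d\bigr\rangle .
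$$
By (2.7),
$$
N_iC_i(A)=\frac12\sum_{a+b-f=k_i}H(k_i,f\,|\,a,b)\,A_aA_bA_f .
\tag{4.1}
$$

Set $c=d+f$ and $s=d\cdot f$. A direct computation from (2.6) gives
$$
\begin{aligned}
u_f\cdot\nabla u_d&=\Bigl(-\frac{id}{2K_d}\Bigl[1+\frac s{K_f}-\Bigl(1-\frac s{K_f}\Bigr)\cos2x_3\Bigr],\ \ \frac12\Bigl(1-\frac s{K_f}\Bigr)\sin2x_3\Bigr)e^{ic\cdot x},\\
u_f\cdot\nabla\theta_d&=\frac{1-s/K_f}{2(K_d+1)}\,\sin2x_3\;e^{ic\cdot x}.
\end{aligned}
\tag{4.2}
$$
Assume first that $c\ne0$. Then $S(X_a,X_b)$ lies in the span of the three velocity fields
$$
V_1=\Bigl(\frac{ic^\perp}{|c|},\,0\Bigr)e^{ic\cdot x},\qquad
V_2=V_1\cos2x_3,\qquad
V_3=\Bigl(\frac{2ic}{K_c}\cos2x_3,\ \sin2x_3\Bigr)e^{ic\cdot x},
$$
and the temperature field $V_4=\sin2x_3\,e^{ic\cdot x}$. Here $c^\perp=(-c_2,c_1)$. With $D=K_c+4$, the matrix with entries $-\langle LV_p,V_{p'}\rangle$ is
$$
\Lambda=(K_c)\oplus\Bigl(\frac D2\Bigr)\oplus
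\begin{pmatrix}D^2/(2K_c)&-R/2\\-R/2&RD/2\end{pmatrix}.
$$

Let $G_p(d,f)=\langle S(X_{-f},V_p),X_d\rangle$, and abbreviate
$$
\chi=\frac{d_1f_2-d_2f_1}{|c|},\qquad \sigma=\frac s{K_dK_f},\qquad \omega=\frac R{(K_d+1)(K_f+1)} .
$$
Then
$$
\begin{aligned}
G_1&=\frac\chi2\Bigl(1-\frac1{K_d}-2\sigma+P\omega\Bigr),\qquad\qquad
G_2=-\frac\chi4\Bigl(1-\frac1{K_d}+2\sigma+P\omega\Bigr),\\
G_3&=(1+\sigma+P\omega)\,\frac{K_d-K_f}{4K_c}-\frac14\Bigl(1-\frac s{K_f}\Bigr)\Bigl(1+\frac{2(K_d+s)}{K_dK_c}\Bigr),\\
G_4&=-\frac{RP\,(1-s/K_f)}{4(K_d+1)} .
\end{aligned}
\tag{4.3}
$$
To verify this, split $G_p$ into two parts. The part $\langle B(X_{-f},V_p),X_d\rangle$ equals $-\langle V_p,B(X_f,X_d)\rangle$ and is obtained from (4.2). The part $\langle B(V_p,X_{-f}),X_d\rangle$ takes the values
$$
\frac\chi2(1-\sigma+P\omega),\qquad -\frac\chi4(1+\sigma+P\omega),\qquad (1+\sigma+P\omega)\frac{K_d-K_f}{4K_c},\qquad 0
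$$
for $p=1,2,3,4$, respectively.

By the antisymmetry of $B$, the numbers $F_p(a,b)=\langle S(X_a,X_b),V_p\rangle$ are given by
$$
F_p(a,b)=-G_p(a,b)-G_p(b,a).
$$
In particular,
$$
F_1(a,b)=-2F_2(a,b)=-\chi(a,b)\,\frac{K_a-K_b}{2K_aK_b}.
\tag{4.4}
$$
Writing $G=G(d,f)$ and $F=F(a,b)$, we have $H=-G^{\top}\Lambda^{-1}F$. Explicitly,
$$
H=-\frac{G_1F_1}{K_c}-\frac{2G_2F_2}D
-\frac{2K_cD}{D^3-RK_c}\Bigl(G_3+\frac{G_4}D\Bigr)\Bigl(F_3+\frac{F_4}D\Bigr)
-\frac{2G_4F_4}{RD}.
\tag{4.5}
$$
If $c=0$, then the velocity part of $S(X_a,X_b)$ vanishes by (4.2). In this case only the last term in (4.5) is present.

### 4.2. Resonant triples

The terms in (4.1) correspond to triples of vectors in $\mathcal K$ whose sum is $k_i$. Each component of such a vector has absolute value between $216\ell$ and $219\ell$. So in each of the two components, two members of the triple are positive and one is negative.

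If the same member is negative in both components, then the triple is $k_j,k_l,-k_m$ with $j+l-m=i$.

Otherwise the triple is $k_j,k_l^*,-k_m^*$, where the star denotes a change of sign in the second component. Comparing components gives $j+l-m=i=j-l+m$. Hence $j=i$ and $l=m$.

This proves (3.2), with
$$
N_i\,c_{jlm}=H(k_i,-k_l\,|\,k_j,-k_m)+\tfrac12H(k_i,k_m\,|\,k_j,k_l),
\tag{4.6}
$$
$$
N_i\,\gamma_{il}=H(k_i,k_l^*\,|\,k_i,k_l^*)+H(k_i,-k_l^*\,|\,k_i,-k_l^*)+H(k_i,-k_i\,|\,k_l^*,-k_l^*).
\tag{4.7}
$$

### 4.3. Proof of the bounds (3.3)

We use repeatedly that $|K_j-\frac12|<1.1\cdot10^{-5}$ and $|q|^2<1.1\cdot10^{-5}$. In particular, $N_i=\frac32(1+P)$ and $\omega=3$, with relative errors less than $10^{-4}$.

**Differences of nearby vectors.** Consider the first term in (4.6). Here $c=(j-m)q$, so $K_c<10^{-4}$. For both pairs $(d,f)$ and $(a,b)$, we have
$$
|s+\tfrac12|<10^{-4},\qquad |\sigma+2|<4\cdot10^{-4}.
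$$
Thus $G_4\approx-RP/3$ and $F_4\approx2RP/3$. The last term in (4.5), divided by $N_i$, equals
$$
\frac{RP^2/9}{\frac32(1+P)}=g,
$$
up to a relative error less than $5\cdot10^{-4}$. If $j=m$, there are no other terms.

Assume now that $j\ne m$. By (2.4), the two pairs have the same value of $\chi$, and
$$
\chi^2=K_--\tfrac14|q|^2,\qquad \frac{K_a-K_b}{K_c}=\nu_{jm},\qquad \frac{K_d-K_f}{K_c}=\nu_{il}.
$$
The last two numbers have absolute value at most $2$. By (4.3) and (4.4), the first term in (4.5), divided by $N_i$, is
$$
\frac{\chi^2}{4K_aK_b}\cdot\frac{1-K_d^{-1}-2\sigma+P\omega}{N_i}\cdot\nu_{jm}.
$$
The first two factors equal $\frac12$ and $2$, and their product equals $1$ up to an error less than $5\cdot10^{-4}$. This is the contribution of the vertical vorticity. Its weak damping $K_c$ compensates for the small factor $K_a-K_b$ in (4.4).

For the two middle terms in (4.5), we use that $2(K_d+s)/K_c=1+\nu_{il}$. This gives
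$$
|G_2|\le4,\qquad |F_2|\le2\cdot10^{-5},\qquad |G_3|\le10,\qquad |G_4|\le11,\qquad |F_3|\le20,\qquad |F_4|\le22 .
$$
Furthermore, $2K_cD/(D^3-RK_c)<1.3\cdot10^{-5}$. After division by $N_i$, the two middle terms together are less than $10^{-3}$ in absolute value. Altogether,
$$
\bigl|N_i^{-1}H(k_i,-k_l\,|\,k_j,-k_m)-g-\nu_{jm}\bigr|<0.004 .
$$

**Sums of nearby vectors.** In the second term of (4.6), we have $1.99<K_c<2.01$. For both pairs, in either order, $|\chi|\le0.005$ and $|1-s/K_f|\le2\cdot10^{-4}$. Hence
$$
|G_1|,|G_2|\le0.05,\qquad |F_1|,|F_2|\le10^{-6},\qquad |G_3|,|G_4|\le2\cdot10^{-3},\qquad |F_3|,|F_4|\le4\cdot10^{-3}.
$$
It follows from (4.5) that $|H|<10^{-5}$. This proves the first bound in (3.3).

**Nearly orthogonal vectors.** Consider (4.7) with $l=0$. The third term has $c=0$. As above, after division by $N_i$ it lies within $10^{-3}$ of $g$.

In the first two terms, $s=\pm435\,\ell^2(1+i)$, so that $|s|\le0.0046$. Replace $K_d$ and $K_f$ by $\frac12$ and $R$ by $\frac{27}4$, keeping $s$ fixed. Since $K_c$ is close to $1$, this changes $H/N_i$ by less than $10^{-3}$. After this replacement,
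$$
F_1=F_2=0,\qquad F_3=-2G_3=\tfrac32(1-2s),\qquad F_4=-2G_4=\tfrac94P(1-2s).
$$
So $H/N_i$ becomes
$$
h(s)=\frac{2(1-2s)^2}{3(1+P)}
\left[\frac{K_cD}{D^3-\frac{27}4K_c}\Bigl(\frac32+\frac{9P}{4D}\Bigr)^2+\frac{3P^2}{4D}\right],
\qquad K_c=1+2s,\quad D=5+2s .
$$
On the given range of $s$ and $P$, we have $0<h<0.45$ and $|h'|<9h$. Thus each of the two terms lies within $0.02$ of $h(0)$. The second bound in (3.3) follows, with $\gamma=g+2h(0)$. This completes the proof of Lemma 3.1. ∎
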